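# Optimal strong convergence orders for stochastic variational inequalities via barrier-based smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use barrier-based smoothing approximations of the Euclidean projection to discretize diffusions that are confined to a closed convex set by normal reflection and by a self-concordant barrier of weight $\beta\ge0$. The resulting Euler method has strong $L^1$-order $\min\{1,\beta+1/2\}$ on polyhedral sets and positive semidefinite cones, and order $\min\{1,\beta+1/4\}$ for an arbitrary self-concordant barrier. It follows that the optimal order for the Cox–Ingersoll–Ross process of dimension $\delta$ on equidistant grids is $\min\{1,\delta/2\}$, which matches the known lower bounds. We also obtain order one for the orthogonal, unitary and symplectic Dyson Brownian motions with any number of particles. For $\beta=0$ we raise the order of the projected Euler method with additive noise on a general convex body from $1/4$ to the optimal value $1/2$.

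## 1 Introduction

Let $K\subsetneq\mathbb R^d$ be a closed convex set with nonempty interior, $f$ a self-concordant barrier of $K$, and $W$ a standard Brownian motion. Given $\beta\ge0$, a drift $b$ and $x_0\in\operatorname{int}K$, we consider the stochastic variational inequality

$$
X_t=x_0+\int_0^tb(X_s)\,ds+W_t-A_t\in K,\qquad dA_t=\beta\nabla f(X_t)\,dt+\nu_t\,d\ell_t. \tag{1}
$$

Here $\ell$ is continuous and nondecreasing, it grows only when $X_t\in\partial K$, and $\nu_t$ is an outer unit normal at $X_t$. For $\beta=0$ this is a reflected diffusion. For $K=\mathbb R_+$ and $f=-\log$ it includes the square root of the Cox–Ingersoll–Ross (CIR) process of dimension $\delta=2\beta+1$. On Weyl chambers it includes Dyson Brownian motion and the radial Dunkl processes.

We want to approximate $X$ from the values of $W$ at the times $t_k=kh\le T$. We say that an approximation $(Y_k)$ *has order* $\gamma$ if, for every $\varepsilon>0$ and all small $h$,

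$$
\max_{t_k\le T}\mathbb E|X_{t_k}-Y_k|\le C_\varepsilon h^{\gamma-\varepsilon}.
$$

The singularity at the boundary has left a gap in each of the three examples. We review the best results known to us.

For the CIR process, Alfonsi [1] introduced a drift-implicit method. It has order $1/2$ for $\delta>2$ [10], a positive order for $\delta>1$ [15], and order $1$ for sufficiently large $\delta$ [2, 20], for instance $\delta>4$. Hefter and Herzwurm [11] obtained order $\min\{1,\delta\}/2$ for all $\delta>0$ with a truncated Milstein method. In the other direction, Hefter and Jentzen [13] proved that no method on an equidistant grid has order above $\delta/2$ when $\delta<2$. For $\delta\ge2$, order $1$ cannot be exceeded [12]. The upper and lower bounds thus differ on an interval of dimensions that begins at $1$ and contains the Feller threshold $\delta=2$.

For Dyson-type systems, Ngo and Taguchi [21] proved orders $1/2$ and $1$ when the repulsion exceeds a threshold that grows with the number of particles. They treat radial Dunkl processes without collisions in [22]. These arguments use negative moments of the distance to the boundary, and the required moments are infinite when the repulsion is weak.

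For reflected diffusions, Pettersson [23] and Słomiński [24] proved that the projected Euler method has order $1/2$ on polyhedra and order $1/4$ on general convex sets. The exponent $1/4$ also appears for additive noise, in the analysis of the projected Langevin algorithm [16].

Our starting point is the barrier-based smoothing approximation $p_\mu=(I+\mu^2\nabla f)^{-1}$ of the projection $\Pi_K$. It was introduced by Chua and Li [9] for cones and extended to convex sets in [8]. Hien and Chua [14] used it to solve deterministic variational inequalities. They controlled its derivatives through self-concordance, and showed for several classes of sets that its Jacobian approaches that of $\Pi_K$. With $\mu^2=\beta h$, the same map is the implicit Euler step for (1). Its Jacobian therefore governs the propagation of discretization errors in all three examples.

### 1.1 Contribution

We prove the following orders for the method $Y_{k+1}=p_{\sqrt{\beta h}}\big(Y_k+hb(Y_k)+W_{t_{k+1}}-W_{t_k}\big)$. The drift is $C^2$ with bounded derivatives. The set satisfies an interior ball condition, which holds for all convex bodies, cones and polyhedra.

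| Set and barrier | Weight | Order |
|---|---|---|
| polyhedral set, logarithmic barrier | $\beta>0$ | $\min\{1,\beta+1/2\}$ |
| positive semidefinite cone, $-\log\det$ | $\beta>0$ | $\min\{1,\beta+1/2\}$ |
| general convex set | $\beta=0$ | $1/2$ |
| general convex set, any self-concordant barrier | $\beta>0$ | $\min\{1,\beta+1/4\}$ |

The exponents in the first three rows cannot be improved by any method on the same grid, already for $K=\mathbb R_+$. In particular, the first row closes the gap for the CIR process.

The large local errors occur near the boundary and are almost normal to it. It is well known that the derivative of a reflected flow in a smooth domain loses its normal component at the boundary; see [5]. We need a quantitative version for the discrete method on nonsmooth sets. We show that $\mathrm Dp_\mu$ acts on a normal vector approximately as multiplication by $\det\mathrm Dp_\mu$. Products of these determinants can then be estimated by a change of variables.

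### 1.2 Organization and notation

Section 2 collects properties of barriers and proves the Jacobian estimate. Section 3 proves the convergence theorem under an integral condition on the boundary. Section 4 verifies this condition and derives the applications, and Section 5 concludes. Two technical proofs are in the appendix.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for operator norms, and $B(x,r)$ for the closed ball. We put $\rho(x)=\operatorname{dist}(x,\mathbb R^d\setminus K)$. A *normal* is an outer unit normal of $K$, and $Q_n=I-nn^T$. For each $z$, $n(z)$ is a measurably chosen normal at a boundary point nearest to $z$. Constants $C,c>0$ may depend on $K,f,\beta,b,x_0,T$, but not on $h$. We use the standard volume bound for convex sets

$$
\operatorname{vol}\{z\in B(y,s):\operatorname{dist}(z,\partial K)\le r\}\le Crs^{d-1}. \tag{2}
$$

## 2 Preliminaries

**Definition 1.** Let $f\in C^3(\operatorname{int}K)$ be convex and tend to $\infty$ at $\partial K$. Put $\|v\|_x^2=\mathrm D^2f(x)[v,v]$. We call $f$ a *$\vartheta$-self-concordant barrier* if

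$$
|\mathrm Df(x)[v]|\le\sqrt\vartheta\,\|v\|_x,\qquad|\mathrm D^3f(x)[v,v,v]|\le2\|v\|_x^3
$$

for all $x$ and $v$.

**Proposition 1.** *Let $x,y\in\operatorname{int}K$.*

1. *If $B(\gamma,\omega)\subset K$ with $\omega\ge0$, then $\omega|\nabla f(x)|\le\langle\nabla f(x),x-\gamma\rangle+\vartheta$.*
2. *If $\|v\|_x<1$, then $x+v\in\operatorname{int}K$. If $x\pm v\in K$, then $\|v\|_x\le3\vartheta$. Moreover $|\mathrm D^3f(x)[u,v,w]|\le2\|u\|_x\|v\|_x\|w\|_x$. Consequently*
$$
\|\nabla^2f(x)\|\ge\rho(x)^{-2},\qquad\|\mathrm D^kf(x)\|\le C\rho(x)^{-k}\quad(k=1,2,3).
$$
3. *$f(y)\le f(x)+\vartheta\log\big(1+|y-x|/\rho(y)\big)$.*
4. *If $\rho(y)<\rho(x)$, then*
$$
\langle\nabla f(y)-\nabla f(x),y-x\rangle\ge\frac{\rho(x)}{\rho(y)}-2,\qquad f(y)\ge f(x)+\langle\nabla f(x),y-x\rangle+\log\frac{\rho(x)}{\rho(y)}-1 .
$$

*Proof.* Items 1–3 are standard; see [18, Sections 4.1–4.2] and [19, Section 2.3 and Appendix 1]. For item 4, put $\varphi(t)=f(x+t(y-x))$. Since $\rho$ is concave on $K$, the ray reaches $\partial K$ no later than $t^*=\rho(x)/(\rho(x)-\rho(y))$. Item 2 gives $\varphi''(t)\ge(t^*-t)^{-2}$ on $[0,1]$. Integrating once and twice gives the two inequalities. ∎

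**Definition 2.** The *barrier-based smoothing approximation* is defined by $p_0=\Pi_K$ and, for $\mu>0$, by

$$
p_\mu(z)+\mu^2\nabla f(p_\mu(z))=z .
$$

**Proposition 2** ([8, 14]). *The map $p_\mu$ is nonexpansive, and $|p_\mu(z)-\Pi_K(z)|\le\sqrt\vartheta\,\mu$. For $\mu>0$ it is a diffeomorphism of $\mathbb R^d$ onto $\operatorname{int}K$, with*

$$
\mathrm Dp_\mu(z)=\big(I+\mu^2\nabla^2f(p_\mu(z))\big)^{-1}.
$$

From now on $p=p_{\sqrt{\beta h}}$. The next quantity measures how far the problem is from being one-dimensional in a given ball.

**Definition 3.** The *angle* $\alpha(x,r)$ is the least $\alpha\ge0$ such that the following hold for every normal $n$ at a point of $\partial K\cap B(x,r)$.

- $|Q_n\nu|\le\alpha$ for every normal $\nu$ at a point of $\partial K\cap B(x,r)$.
- If $\beta>0$, then for all $y\in B(x,r)\cap\operatorname{int}K$,
$$
|Q_n\nabla f(y)|\le\alpha|\nabla f(y)|,\qquad\|Q_n\nabla^2f(y)\|\le\frac{\alpha}{\rho(y)^2},\qquad\|Q_n\mathrm D^2\nabla f(y)\|\le\frac{\alpha}{\rho(y)^3}.
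$$

The angle is zero if the ball misses $\partial K$, and it is monotone under inclusion of balls. By Proposition 1 it is bounded by a constant.

**Proposition 3.** *Let $n$ be a normal at a point of $\partial K\cap B(x,r)$. Suppose that $p(z)\in B(x,r)$ and that $P=\mathrm Dp(z)$ exists, with $z\notin\partial K$ if $\beta=0$. Then $0\le\det P\le1$ and*

$$
|Pn-(\det P)\,n|\le C\,\alpha(x,r)\,(1-\det P).
$$

*Proof.* Write $\alpha=\alpha(x,r)$ and $Q=Q_n$. First let $\beta=0$. If $z\in\operatorname{int}K$, then $P=I$. Otherwise $P$ annihilates the normal $\nu=(z-p(z))/|z-p(z)|$. Hence $\det P=0$ and $|Pn|=|PQ_\nu n|\le\alpha$.

Now let $\beta>0$. Then $P=(I+H)^{-1}$ with $H\succeq0$, and $\|QH\|\le\alpha\|H\|$ by Proposition 1(2). The eigenvalues of $P$ lie in $[\det P,1]$, so we may assume $\alpha\le1/4$.

Put $a=\langle n,Hn\rangle$. We have $\|H-a\,nn^T\|\le2\alpha\|H\|$, and therefore $\|H\|\le2a$. It follows that

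$$
\Big|Pn-\frac n{1+a}\Big|=\frac{|P(a\,nn^T-H)n|}{1+a}\le\frac{4\alpha a}{1+a}.
$$

By Hadamard's inequality, $1+a\le\det(I+H)\le(1+a)e^{\operatorname{tr}QHQ}$. Hence

$$
0\le\frac1{1+a}-\det P\le\frac{\operatorname{tr}QHQ}{1+a}\le\frac{2d\alpha a}{1+a}.
$$

Since $a/(1+a)\le1-\det P$, the result follows. ∎

## 3 A smoothing Euler method

Put $b_h(x)=x+hb(x)$ and $\xi_k=W_{t_{k+1}}-W_{t_k}$.

> **Algorithm 1.** Set $Y_0=x_0$. For $k=0,1,\dots$, compute $Y_{k+1}=p\big(b_h(Y_k)+\xi_k\big)$.

We call $b_h(Y_k)+\xi_k-Y_{k+1}$ the *push* of the step. It equals $\beta h\nabla f(Y_{k+1})$ if $\beta>0$. If $\beta=0$, it is zero or a positive multiple of a normal at $Y_{k+1}$. For grid times $s\le t$, let $\Phi_{s,t}(x)$ be the output at time $t$ of the algorithm started from $x$ at time $s$.

**Assumption 1.** The drift $b$ is $C^2$, and $\mathrm Db$ and $\mathrm D^2b$ are bounded.

**Assumption 2.** There is $r_0\in(0,1]$ such that for every $x\in K$ some point $\hat x\in B(x,1)$ satisfies $B(\hat x,r_0)\subset K$.

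**Assumption 3.** There is $\kappa\in[0,1]$ such that

$$
\int_{B(0,R)}\alpha(x,r)\,dx\le CR^Cr^{1+\kappa}\log(2/r)\qquad(R\ge1,\ 0<r\le1).
$$

Under Assumption 1 the maps $\Phi_{s,t}$ are $C$-Lipschitz. Assumption 2 is Tanaka's condition (B) [25]. It holds for bounded sets and cones by convexity, and for polyhedra by Hoffman's error bound. Assumption 3 is verified in Section 4.

We use two known facts about (1).

- For Lipschitz $b$ it has a pathwise unique strong solution, which spends zero time on $\partial K$ [6, 7, 17].
- If $b=-\nabla\psi$ with $\psi$ smooth and convex, and the measure $\mathbf 1_Ke^{-2\beta f-2\psi}dx$ is finite, then this measure is invariant [3].

### 3.1 A priori estimates

Throughout this section Assumptions 1–3 hold, $h$ is small, and

$$
L=(\log(1/h))^{2/3}.
$$

We write $u\lesssim v$ for $u\le CL^Cv$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(h^q)$ for every $q$. Note that $e^{-cL^2}=O(h^q)$ for every $q$, whereas $e^{CL}=O(h^{-\varepsilon})$ for every $\varepsilon>0$. We fix $\eta\in(L^{-6}/2,L^{-6}]$ such that $\eta/h$ is a power of two.

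**Lemma 1.** *The variables $\sup_{t\le T}|X_t|$ and $\max_k|Y_k|$ have bounded second moments. W.o.p. they are at most $R:=CL$.*

The proof is in Appendix A.1. By this lemma we may multiply $b$ by a smooth cutoff $\chi(x/R)$ that equals one on $B(0,R)$. This preserves Assumption 1 uniformly in $h$ and changes the error by $O(h^q)$ for every $q$. We therefore assume $|b|\le CL$ from now on.

The next lemma is a barrier version of the usual variation estimate for the Skorokhod problem [6, 25]. Consider a piece of the solution, or of the algorithm, over a time interval of length $t$. Write it as $x_s=x+w_s-A_s$, where $w$ collects drift and noise and $A$ collects the pushes. Let $|A|_s$ be the total variation of $A$. For the algorithm, $s$ runs over the grid.

**Lemma 2.** *If $\omega\ge0$ and $B(\gamma+w_s,\omega)\subset K$ for all $s\le t$, then*

$$
|x_s-\gamma-w_s|^2+2\omega|A|_s\le|x-\gamma|^2+2\beta\vartheta s. \tag{3}
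$$

*In particular, if $\sup_s|w_s|\le\omega\le r_0/2$ and $t\le\omega^2$, then $|A|_t\le C\omega$.*

*Proof.* Put $u_s=x_s-\gamma-w_s=x-\gamma-A_s$. Proposition 1(1) and the definition of a normal give

$$
d|u_s|^2=-2\langle u_s,dA_s\rangle\le-2\omega\,d|A|_s+2\beta\vartheta\,ds .
$$

For the algorithm the same argument applies to $|u_{s+h}|^2-|u_s|^2\le-2\langle u_{s+h},A_{s+h}-A_s\rangle$. For the last claim take $\gamma=x+(2\omega/r_0)(\hat x-x)$. ∎

The event

$$
\Omega=\big\{|W_t-W_s|\le L\sqrt{\max\{t-s,h\}}\ \text{ for all }0\le s\le t\le T\big\}
$$

holds w.o.p. On $\Omega$, Lemma 2 applies to the solution and to the algorithm started anywhere in $K$. Over an interval of length $t\ge h$ it gives

$$
\text{displacement and total push}\ \le\ \begin{cases}CL\sqrt t,&t\le L^{-4},\\ CL^3\sqrt t,&t\le T.\end{cases} \tag{4}
$$

The second bound follows from the first by subdividing the interval.

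The weight $\beta$ enters the order only through the following estimate, which is proved in Appendix A.2.

**Lemma 3.** *Let $0\le\phi\le C$ be measurable and supported in $\{x\in K:\rho(x)\le r,\ |x|\le R\}$, where $r<\rho(x_0)$. Then, for every $\varepsilon>0$ and $t\in[\eta,T]$,*

$$
\mathbb E\phi(X_t)\le C_\varepsilon h^{-\varepsilon}\Big(r^{2\beta}\int\phi+h^2\Big).
$$

### 3.2 Propagation of normal errors

We now follow the algorithm in the variable to which $p$ is applied. For $z\in\mathbb R^d$ put

$$
Z_0=z,\qquad Z_{j+1}=b_h(p(Z_j))+\xi_j,\qquad J_j(z)=\frac{\partial Z_j}{\partial z},\qquad V_j(z)=\prod_{i<j}\det\mathrm Dp(Z_i).
$$

For $j\ge1$ the point $Z_j$ has a density. Hence, for almost every $z$, almost surely all $Z_j$ avoid $\partial K$ and are points of differentiability of $p$. The chain rule therefore applies also when $\beta=0$. We have $\|J_j\|\le C$ for $jh\le T$, and $1=V_0\ge V_1\ge\dots\ge0$. Let

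$$
\mathcal L_r=\{z:\operatorname{dist}(z,\partial K)\le r,\ |z|\le L^2\}.
$$

**Proposition 4.** *For $\sqrt h\le r\le L^{-2}$ and measurable $\phi\ge0$,*

$$
h\sum_{0\le j\le T/h}\int_{\mathcal L_r}\mathbb E\big[V_j(z)\,\phi(Z_j)\big]\,dz\le Cr^2\int\phi .
$$

*Proof.* Let $G_j(z)=b_h(p(z))+\xi_j$, with domain $\mathbb R^d$ if $\beta>0$ and $\operatorname{int}K$ if $\beta=0$. Each $G_j$ is a diffeomorphism onto its range. So is $\Gamma_j=G_{j-1}\circ\dots\circ G_0$ on its natural domain, where $\det\mathrm D\Gamma_j\ge cV_j$. Outside this domain $V_j=0$, up to null sets. A change of variables gives

$$
\int_{\mathcal L_r}\mathbb E[V_j\phi(Z_j)]\,dz\le C\int\phi(y)\,\mathbb P\big(y\in\operatorname{ran}\Gamma_j,\ \Gamma_j^{-1}y\in\mathcal L_r\big)\,dy .
$$

Consider the Markov chain $\check Z_0=y$, $\check Z_{j+1}=G_j^{-1}(\check Z_j)$, killed when the inverse does not exist. Reversing the order of the increments shows that the last probability equals $\mathbb P(\check Z_j\in\mathcal L_r)$.

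Put $m=\lceil r^2/h\rceil$. We claim that

$$
\mathbb P(y\notin\operatorname{ran}\Gamma_m)\ge c\qquad\text{for all }y\in\mathcal L_r. \tag{5}
$$

Given (5), each visit of $\check Z$ to $\mathcal L_r$ is followed by killing within $m$ steps with conditional probability at least $c$. The expected number of visits is then at most $1/c$ in each residue class modulo $m$. In total it is at most $m/c$, which proves the proposition.

To prove (5), take $\bar y\in\partial K$ with $|y-\bar y|\le r$. Choose $u$ with $|u|\le1$ and $B(\bar y+u,r_0)\subset K$. Let $M$ be a large constant. Since $r^2\le mh\le2r^2$, Brownian scaling and the Cameron–Martin formula show that the event

$$
\big|W_{jh}-(j/m)Mru\big|\le r\qquad(0\le j\le m)
$$

has probability at least $c(M)>0$. Suppose that it occurs and that $y=Z_m$ for some starting point.

Put $y_j=p(Z_j)$ and $w_j=W_{jh}+h\sum_{i<j}b(y_i)$. As $CLr^2\le r$, we have $|w_j-(j/m)Mru|\le2r$. Lemma 2 gives $|y_0-\bar y|\le CMr\le r_0/2$. By convexity,

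$$
B(y_0+au,\,ar_0/2)\subset K\qquad(0\le a\le1).
$$

With $\gamma=y_0+(4r/r_0)u$, it follows that $\gamma+w_j\in K$ for all $j\le m$ and that $\rho(\gamma+w_m)\ge Mrr_0/2$. Now (3) with $\omega=0$ yields

$$
|y-\gamma-w_m|=|y_{m-1}-\gamma-w_{m-1}|\le C_1r,
$$

where $C_1$ does not depend on $M$. Thus $\rho(y)\ge(Mr_0/2-C_1)r>r$ for large $M$. This contradicts $y\in\mathcal L_r$. ∎

The next proposition is the main step. The trivial bound on its left side is of order $r$.

**Proposition 5.** *For $r\ge\sqrt h$ and $0\le m\le T/h$,*

$$
\int_{\mathcal L_r}\mathbb E\,|J_m(z)\,n(z)|\,dz\lesssim r^{1+\kappa}+\frac{r^2}{r+\sqrt{mh}} .
$$

*Proof.* The claim is trivial if $r>L^{-2}$, so let $r\le L^{-2}$. Since $J_m$ is bounded, we may restrict all expectations to $\Omega$. There, Proposition 2 and (4) give, for $z\in\mathcal L_r$ and $j\le m$,

$$
Z_j,\ p(Z_j)\in B(z,L^4s)\qquad\text{whenever }s\ge r\text{ and }jh\le2s^2. \tag{6}
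$$

Write $n=n(z)$, $P_j=\mathrm Dp(Z_j)$ and $v_j=J_jn-V_jn$. Then $v_0=0$ and

$$
|v_{j+1}|\le(1+Ch)|v_j|+V_j\,|P_jn-(\det P_j)n|+ChV_j .
$$

Put $s_l=2^lr$ and $m_l=\lceil s_l^2/h\rceil$. We apply Proposition 3 with the balls in (6), first for $j<m_0$ and then for $m_l\le j<m_{l+1}$. On each of these ranges the terms $V_j(1-\det P_j)=V_j-V_{j+1}$ telescope. We obtain

$$
|J_mn|\le V_m+Ch\sum_{j<m}V_j+C\alpha(z,L^4r)+C\sum_{l:\,m_l<m}V_{m_l}\,\alpha(z,2L^4s_l). \tag{7}
$$

We now integrate the four terms. All points involved lie in a ball of radius $\lesssim1$, and we restrict the test functions in Proposition 4 to this ball. By Assumption 3 and the boundedness of $\alpha$, the integral of $\alpha(\cdot,s)$ over the ball is $\lesssim s^{1+\kappa}$ for every $s\ge\sqrt h$. This deals with the third term.

For the fourth term, (6) and the monotonicity of $V_j$ and $\alpha$ give

$$
V_{m_l}\,\alpha(z,2L^4s_l)\le\frac1{m_l}\sum_{j<m_l}V_j\,\alpha(Z_j,3L^4s_l).
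$$

By Proposition 4, the integrated expectation is $\lesssim r^2s_l^{-2}s_l^{1+\kappa}\le r^{1+\kappa}$. There are $\lesssim1$ values of $l$.

For the first term, suppose that $mh\ge r^2$. By (6), all $Z_j$ with $j<m$ are within $2L^4\sqrt{mh}$ of $\partial K$. We average over $j$ as above and apply Proposition 4 to the indicator of this layer. Together with (2), this gives

$$
\int_{\mathcal L_r}\mathbb E[\mathbf 1_\Omega V_m]\,dz\lesssim\frac{r^2}{r+\sqrt{mh}} .
$$

For $mh<r^2$ the same bound follows from (2) alone. Summing this bound over the time steps shows that the second term contributes $\lesssim r^2$. ∎

### 3.3 Local errors

Let $I=[s,t]$ be a grid interval of length $|I|\le2\eta$. Put

$$
r_I=L^2\sqrt{|I|},\qquad e_I=X_t-\Phi_{s,t}(X_s).
$$

Then $r_I\le2/L$. We call $I$ *safe* if $\rho(X_s)\ge r_I$. By (4), on $\Omega$ the solution and the restarted algorithm stay in $B(X_s,r_I/4)$ during $I$.

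**Proposition 6.** *W.o.p. the following holds for all such intervals $I$ that are safe or have length $h$. With $r=r_I$,*

$$
\max_{t_k\in I}|X_{t_k}-\Phi_{s,t_k}(X_s)|\lesssim h/r .
$$

*If in addition $\rho(X_s)\le2r$ and $n=n(X_s)$, then*

$$
|Q_ne_I|\lesssim\big(\alpha(X_s,2r)+r\big)\,h/r .
$$

*Proof.* We work on $\Omega$ and write $\alpha=\alpha(X_s,2r)$.

Suppose first that $|I|=h$. Then $e_I$ is the push of the algorithm minus $A_t-A_s$, up to a drift error $O(Lh^{3/2})$. By (4), both pushes have total variation at most $CL\sqrt h$. By Definition 3, $Q_n$ reduces them by the factor $\alpha$. Since $h/r=\sqrt h/L^2$, both claims follow.

Now let $I$ be safe, and put $F=-\beta\nabla f$. On $B(X_s,r/2)$ we have $\rho\ge r/2$. Hence

$$
\|\mathrm D^iF\|\le Cr^{-i-1}\quad(i=0,1,2),\qquad\|Q_n\mathrm D^iF\|\le C\alpha r^{-i-1}\quad(i=1,2),
$$

where the second bound holds when $\rho(X_s)\le2r$. Let $y_k=\Phi_{s,t_k}(X_s)$ and $e_k=X_{t_k}-y_k$. Then

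$$
e_{k+1}=e_k+h\big(b(X_{t_k})-b(y_k)\big)+h\big(F(X_{t_{k+1}})-F(y_{k+1})\big)+\zeta_k, \tag{8}
$$

where

$$
\zeta_k=\int_{t_k}^{t_{k+1}}(t_{k+1}-u)\,d\big[b(X_u)\big]-\int_{t_k}^{t_{k+1}}(u-t_k)\,d\big[F(X_u)\big].
$$

We apply Itô's formula, stopped at the exit from $B(X_s,r/2)$. The partial sums $S_k$ of the $\zeta_k$ have a finite variation part $\lesssim h|I|r^{-3}$. Their martingale part has quadratic variation at most $Ch^2|I|r^{-4}$. The exponential martingale inequality gives $\max_k|S_k|\lesssim h/r$ w.o.p.

Both $n$ and $\alpha$ are known at time $s$. The same argument therefore gives $\max_k|Q_nS_k|\lesssim(\alpha+r^2)h/r$, where $r^2$ accounts for the terms in $b$.

Summing (8) yields

$$
\max_k|e_k|\le\max_k|S_k|+C|I|r^{-2}\max_k|e_k| .
$$

Since $|I|r^{-2}=L^{-4}$, the first claim follows. Applying $Q_n$ before summing yields

$$
|Q_ne_I|\le\max_k|Q_nS_k|+C|I|(\alpha r^{-2}+1)\max_k|e_k|,
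$$

which gives the second claim. A union bound over the $O(h^{-2})$ intervals completes the proof. ∎

### 3.4 Global convergence

**Theorem 1.** *Under Assumptions 1–3, Algorithm 1 has order $\min\{1,\beta+\kappa/2\}$.*

*Proof.* Fix $t_N\le T$. By Lemma 1 we may discard events of probability $O(h^q)$ with $q$ large. The interval $[0,2\eta]$ is safe because $x_0\in\operatorname{int}K$. Proposition 6 therefore settles the case $t_N\le2\eta$, and we assume $t_N>2\eta$.

*Step 1: a partition of the time interval.* Divide $[0,t_N]$ into a first interval with length in $[\eta,2\eta)$, which is safe, and further intervals of length $\eta$. Bisect repeatedly every interval that is unsafe and longer than $h$. Summing over the intervals $I=[s,t]$ of the resulting partition gives

$$
|X_{t_N}-Y_N|\le\sum_I\mathcal E_I,\qquad\mathcal E_I=\big|\Phi_{t,t_N}(X_t)-\Phi_{t,t_N}(X_t-e_I)\big| .
$$

There are $\lesssim1$ intervals that were never bisected. Each has $r_I\ge1/(2L)$, so together they contribute $\lesssim h$.

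Every other interval $I$ has an unsafe parent. With $r=r_I$, (4) then gives $\rho(X_s)\le2r$ and $\rho(X_t)\le2r$. By Proposition 6, the following event $\mathcal A_I$ occurs:

- $|X_t|\le R$, $\rho(X_t)\le2r$ and $|e_I|\lesssim h/r$;
- $|Q_ne_I|\lesssim(\alpha(X_t,3r)+r)\,h/r$ for some normal $n$ at a point of $\partial K\cap B(X_t,3r)$.

This event is determined by the path up to time $t$. It remains to bound $\sum_I\mathbb E[\mathbf 1_{\mathcal A_I\cap\Omega}\,\mathcal E_I]$ over the deterministic family of all intervals that bisection can produce. All of these have $t\ge\eta$.

*Step 2: the contribution of one interval.* Let $t=t_k<t_N$ and $m=N-k-1$. Put

$$
e'=b_h(X_t)-b_h(X_t-e_I),\qquad z_a=b_h(X_t)-ae'+\xi_k\quad(0\le a\le1).
$$

Given the past up to time $t$, each $z_a$ has a density bounded by $Ch^{-d/2}$. By Fubini's theorem, almost surely the chain rule holds at $z_a$ for almost every $a$. Since $p$ is nonexpansive,

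$$
\mathcal E_I\le\int_0^1|J_m(z_a)e'|\,da,
$$

where $J_m$ is built from the increments after time $t+h$.

On $\mathcal A_I\cap\{|\xi_k|\le L\sqrt h\}$ we have $|z_a-X_t|\le\omega$, for a deterministic $\omega\lesssim\sqrt h$. Put $r'=3r+2\omega$, so that $r'\lesssim r$. Then $z_a\in\mathcal L_{r'}$, and both $n$ and $n(z_a)$ are normals at points of $B(X_t,r')$. We split $e'=e_I+O(h|e_I|)$ into its components parallel and orthogonal to $n(z_a)$. This gives

$$
|J_m(z_a)e'|\lesssim\frac hr\Big(|J_m(z_a)\,n(z_a)|+\alpha(X_t,r')+r\Big).
$$

Let $\bar g(x)$ be the average of $z\mapsto\mathbb E|J_m(z)n(z)|$ over $B(x,\omega)$. The density bound for $z_a$ and the independence of the later increments yield

$$
\mathbb E[\mathbf 1_{\mathcal A_I\cap\Omega}\,\mathcal E_I]\lesssim\frac hr\,\mathbb E\phi_I(X_t),\qquad\phi_I=\mathbf 1_{K\cap B(0,R)\cap\{\rho\le2r\}}\big(\bar g+\alpha(\cdot,r')+r\big).
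$$

The function $\phi_I$ is bounded by a constant. By Proposition 5, Assumption 3 and (2),

$$
\int\phi_I\lesssim r^{1+\kappa}+\frac{r^2}{r+\sqrt{t_N-t}} . \tag{9}
$$

If $t=t_N$, the last two estimates hold with $\bar g=1$.

*Step 3: summation.* Fix the length $|I|$, and hence $r$. There are $\lesssim r^{-2}$ intervals of this length, and the sum of the right sides of (9) over them is $\lesssim r^{\kappa-1}$. By Lemma 3 their total contribution is

$$
\lesssim C_\varepsilon h^{-\varepsilon}\big(h\,r^{2\beta+\kappa-2}+h\big)\le2C_\varepsilon h^{\min\{1,\beta+\kappa/2\}-\varepsilon},
$$

where we used $\sqrt h\le r\le1$. There are $O(\log(1/h))$ possible lengths, and $\varepsilon>0$ is arbitrary. ∎

## 4 Application to specific convex sets

We use the following barriers.

1. For a polyhedral set $K=\{x:l_i(x)\ge0,\ 1\le i\le q\}$ we take $f=-\sum_iw_i\log l_i$ with weights $w_i\ge1$. Here the $l_i$ are affine, $|\nabla l_i|=1$, and the hyperplanes $\{l_i=0\}$ are distinct. Redundant inequalities are allowed.
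2. For the positive semidefinite cone with the Frobenius inner product we take $f=-\log\det$.

**Theorem 2.** *Let Assumption 2 hold. Then Assumption 3 holds with $\kappa=1$ in each of the following cases:*

- *$\beta=0$ and $K$ is arbitrary;*
- *$K$ is a polyhedral set or a positive semidefinite cone, with the barrier above.*

*For an arbitrary self-concordant barrier it holds with $\kappa=1/2$. Consequently, under Assumption 1, Algorithm 1 has the orders listed in Section 1.1.*

We prove the theorem case by case. Since $\alpha$ is bounded, only small $r$ need be considered.

### 4.1 General convex sets with $\beta=0$

We denote the angle in this case by $\alpha_0$. Translate so that $0\in\operatorname{int}K$, and let $g$ be the Minkowski gauge of $K$. It is convex, Lipschitz and positively homogeneous. Its distributional Laplacian $\Delta g$ is a nonnegative measure.

If $\nu$ is a normal at $y$, then $\nu/\langle\nu,y\rangle$ belongs to $\partial g(y)$ and has norm at least $1/|y|$. Hence, for $|x|\le R$,

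$$
\alpha_0(x,r)\le(R+1)\operatorname{diam}\partial g(B(x,r)).
$$

Let $\tilde g\ge0$ be $g$ minus a supporting affine function at $x$. By convexity, the subgradients of $\tilde g$ on $B(x,r)$ have norm at most

$$
r^{-1}\sup_{B(x,2r)}\tilde g\le Cr^{-d-1}\int_{B(x,3r)}\tilde g .
$$

Convexity and integration by parts also give

$$
\int_{B(x,3r)}\tilde g\le\int_{B(x,3r)}\langle y-x,\nabla\tilde g(y)\rangle\,dy=\frac12\int\big(9r^2-|y-x|^2\big)_+\,\Delta g(dy).
$$

Therefore $\alpha_0(x,r)\le CRr^{1-d}\Delta g(B(x,3r))$. Integrating over those $x$ whose ball meets $\partial K$, we get

$$
\int_{B(0,R)}\alpha_0(x,r)\,dx\le CRr\,\Delta g(S),\qquad S=\{|g-1|\le Cr\}\cap B(0,4R).
$$

The set $S$ has at least $c/r$ disjoint dilates $\lambda S$ with $\lambda\in[1,2]$. By homogeneity, $\Delta g(\lambda S)=\lambda^{d-1}\Delta g(S)$. Since $g$ is Lipschitz, $\Delta g(B(0,8R))\le CR^{d-1}$. Hence $\Delta g(S)\le CR^{d-1}r$, and

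$$
\int_{B(0,R)}\alpha_0(x,r)\,dx\le CR^dr^2. \tag{10}
$$

This is Assumption 3 with $\kappa=1$. ∎

### 4.2 General self-concordant barriers

Let $n$ be a normal at a point of $B(x,r)$, and let $y\in B(x,r)\cap\operatorname{int}K$. Put

$$
s=\sqrt r,\qquad a=\alpha_0(x,s)+s,\qquad t=\rho(y)/(8a).
$$

Since $\rho(y)\le2r$, we have $t\le s/4$.

We claim that $y\pm tv\in K$ for every unit vector $v\perp n$. Otherwise the segment contains a boundary point $y'\in B(x,s)$. A normal $\nu$ at $y'$ then satisfies $\rho(y)\le\langle\nu,y'-y\rangle\le ta$, which is false.

Proposition 1(2) now gives $\|v\|_y\le Ca/\rho(y)$, and $\|w\|_y\le C/\rho(y)$ for all unit vectors $w$. By Definition 1 and Proposition 1(2),

$$
\|\mathrm D^kf(y)[v,\cdot,\dots,\cdot]\|\le Ca\,\rho(y)^{-k}\qquad(k=1,2,3).
$$

Proposition 1(4), applied to $\hat y$ and $y$, gives $|\nabla f(y)|\ge c/\rho(y)$. Thus $\alpha(x,r)\le C(\alpha_0(x,s)+s)$.

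Finally, $\alpha_0(x,s)$ is at most the average of $\alpha_0(\cdot,2s)$ over $B(x,s)$. We integrate over the layer of width $r$ around $\partial K$ and use (2) and (10):

$$
\int_{B(0,R)}\alpha(x,r)\,dx\le\frac{Cr}s\int_{B(0,2R)}\alpha_0(y,2s)\,dy+CR^{d-1}rs\le CR^dr^{3/2}.
$$

This is Assumption 3 with $\kappa=1/2$. ∎

### 4.3 Polyhedral sets

For a half-space $\alpha=0$. Otherwise let $\tau(x)$ be the second smallest of the numbers $|l_i(x)|$. Suppose that $B(x,r)$ meets $\partial K$ and that $\tau(x)\ge C_1r$, with $C_1$ large.

Then exactly one hyperplane meets the ball, say $\{l_1=0\}$, and the only normal is $n=-\nabla l_1$. On the part of the ball inside $K$ we have $\rho=l_1\le2r$ and $l_i\ge\tau(x)/2$ for $i\neq1$. In particular $|\nabla f|\ge c/\rho$.

The projector $Q_n$ annihilates the derivatives of $\log l_1$. The $k$-th derivatives of the other terms are $O(\tau(x)^{-k})$. Hence $\alpha(x,r)\le Cr/\tau(x)$. As $\alpha$ is bounded, we obtain for all $x$

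$$
\alpha(x,r)\le C\sum_{i\ne j}\mathbf 1_{\{|l_i(x)|\le r\}}\frac r{r+|l_j(x)|}.
$$

If two hyperplanes are not parallel, we use $l_i$ and $l_j$ as coordinates. The corresponding term then has integral at most $CR^dr^2\log(2/r)$ over $B(0,R)$. If they are parallel, the denominator is bounded below and the integral is at most $CR^dr^2$. ∎

### 4.4 Positive semidefinite cones

Matrices of order one are covered by Section 4.3. For larger orders, let $\lambda_1\le\lambda_2\le\cdots$ denote the eigenvalues. If $B(x,r)$ meets $\partial K$, then $|\lambda_1(x)|\le r$. Suppose that $\tau:=|\lambda_2(x)|\ge C_1r$.

On the ball the smallest eigenvalue is then simple, and its spectral projector varies by $O(r/\tau)$. Every normal in the ball has the form $n=-uu^T$, where $uu^T$ is such a projector. For $y\succ0$ in the ball we have $\rho(y)=\lambda_1(y)\le2r$, so

$$
y^{-1}=\rho(y)^{-1}\big(uu^T+O(r/\tau)\big).
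$$

The derivatives of the barrier are

$$
\nabla f(y)=-y^{-1},\qquad\nabla^2f(y)[v]=y^{-1}vy^{-1},\qquad\mathrm D^2\nabla f(y)[v,w]=-y^{-1}(vy^{-1}w+wy^{-1}v)y^{-1}.
$$

In each of them the leading term is a multiple of $uu^T$, which $Q_n$ annihilates. Therefore, for all $x$,

$$
\alpha(x,r)\le C\,\mathbf 1_{\{|\lambda_1(x)|\le r\}}\frac r{r+|\lambda_2(x)|}.
$$

On $B(0,R)$ the Jacobian in Weyl's integration formula is at most $CR^C$. Integration over the eigenvalues gives $CR^Cr^2\log(2/r)$. This completes the proof of Theorem 2. ∎

### 4.5 The CIR process and interacting particles

Consider the CIR equation

$$
dU_t=(a-\lambda U_t)\,dt+\sigma\sqrt{U_t}\,dW_t,
$$

with $a,\sigma,U_0>0$ and $\lambda\ge0$. Its dimension is $\delta=4a/\sigma^2$.

**Corollary 1.** *Let $\delta\ge1$ and $Y_0=2\sqrt{U_0}/\sigma$, and put*

$$
z_k=(1-\lambda h/2)Y_k+\xi_k,\qquad Y_{k+1}=\tfrac12\Big(z_k+\sqrt{z_k^2+2(\delta-1)h}\Big).
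$$

*Then $\sigma^2Y_k^2/4$ approximates $U_{t_k}$ with order $\min\{1,\delta/2\}$. For every $\delta>0$, this is the best order attainable from the values of $W$ on an equidistant grid.*

*Proof.* Let $X$ solve (1) with $K=\mathbb R_+$, $f=-\log$, $\beta=(\delta-1)/2$, $b(x)=-\lambda x/2$ and $x_0=Y_0$. Itô's formula and pathwise uniqueness give $U=\sigma^2X^2/4$. The recursion above is Algorithm 1 for $X$. The upper bound follows from Theorems 1 and 2, together with Lemma 1 and $|X^2-Y^2|=(X+Y)|X-Y|$. For $\delta<1$, order $\delta/2$ is attained in [11].

For the converse, let $\hat U$ be a measurable function of $W_{T/N},\dots,W_T$. Then $\mathbb E|U_T-\hat U|\ge cN^{-\delta/2}$ for $\delta<2$ by [13], and $\mathbb E|U_T-\hat U|\ge cN^{-1}$ for $\delta\ge2$ by [12]. ∎

These lower bounds also show that the exponent $\min\{1,\beta+1/2\}$ cannot be improved for $X$ itself. Indeed, clipping an approximation of $X_T$ to $[0,R]$ and squaring it loses only a logarithmic factor.

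**Corollary 2.** *Let $\beta_D>0$, and consider Dyson Brownian motion*

$$
dX^i_t=\frac{\beta_D}2\sum_{j\ne i}\frac{dt}{X^i_t-X^j_t}+b^i(X_t)\,dt+dW^i_t,\qquad X^1_0<\dots<X^d_0,
$$

*with $b$ as in Assumption 1. For every $d$, Algorithm 1 has order $\min\{1,(1+\beta_D)/2\}$. For a radial Dunkl process with smallest multiplicity $k_{\min}>0$, started inside the Weyl chamber of a reduced root system, it has order $\min\{1,k_{\min}+1/2\}$.*

*Proof.* Weyl chambers are polyhedral. Apply Theorem 2 to the root hyperplanes, with $\beta=\beta_D/2$ in the first case and $\beta=k_{\min}$ in the second. The weights are the multiplicities divided by $\beta$. ∎

In particular, the order is one for $\beta_D=1,2,4$. It stays above $1/2$ in the range $0<\beta_D<1$, where the particles collide.

## 5 Conclusion

We studied the Euler method whose step is the barrier-based smoothing approximation of the projection. Proposition 3 compares its action on normal errors with its action on volumes, and Proposition 4 bounds these volumes. Together they yield the optimal order for the CIR process and for the projected Euler method on general convex sets. They also give orders for Dyson and radial Dunkl processes at every positive repulsion.

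Our bounds concern equation (1), in which the noise is additive and isotropic. They are stated for an interior starting point and for the $L^1$-error at each grid time, and they lose a factor $h^{-\varepsilon}$. We have not determined the corresponding orders for the supremum over time, for higher moments, or for general diffusion coefficients. We also do not know whether the exponent $\beta+1/4$ is sharp for arbitrary self-concordant barriers.

## References

1. A. Alfonsi. On the discretization schemes for the CIR (and Bessel squared) processes. *Monte Carlo Methods Appl.* 11, 2005.
2. A. Alfonsi. Strong order one convergence of a drift implicit Euler scheme: application to the CIR process. *Statist. Probab. Lett.* 83, 2013.
3. L. Ambrosio, G. Savaré, L. Zambotti. Existence and stability for Fokker–Planck equations with log-concave reference measure. *Probab. Theory Related Fields* 145, 2009.
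4. M. Arnaudon, A. Thalmaier, F.-Y. Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. *Bull. Sci. Math.* 130, 2006.
5. K. Burdzy. Differentiability of stochastic flow of reflected Brownian motions. *Electron. J. Probab.* 14, 2009.
6. E. Cépa. Problème de Skorohod multivoque. *Ann. Probab.* 26, 1998.
7. E. Cépa, D. Lépingle. Diffusing particles with electrostatic repulsion. *Probab. Theory Related Fields* 107, 1997.
8. C. B. Chua, L. T. K. Hien. A superlinearly convergent smoothing Newton continuation algorithm for variational inequalities over definable sets. *SIAM J. Optim.* 25, 2015.
9. C. B. Chua, Z. Li. A barrier-based smoothing proximal point algorithm for NCPs over closed convex cones. *SIAM J. Optim.* 23, 2013.
10. S. Dereich, A. Neuenkirch, L. Szpruch. An Euler-type method for the strong approximation of the Cox–Ingersoll–Ross process. *Proc. R. Soc. A* 468, 2012.
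11. M. Hefter, A. Herzwurm. Strong convergence rates for Cox–Ingersoll–Ross processes – full parameter range. *J. Math. Anal. Appl.* 459, 2018.
12. M. Hefter, A. Herzwurm, T. Müller-Gronbach. Lower error bounds for strong approximation of scalar SDEs with non-Lipschitzian coefficients. *Ann. Appl. Probab.* 29, 2019.
13. M. Hefter, A. Jentzen. On arbitrarily slow convergence rates for strong numerical approximations of Cox–Ingersoll–Ross processes and squared Bessel processes. *Finance Stoch.* 23, 2019.
14. L. T. K. Hien, C. B. Chua. A global linear and local superlinear (quadratic) inexact non-interior continuation method for variational inequalities over general closed convex sets. arXiv preprint, 2018.
15. M. Hutzenthaler, A. Jentzen, M. Noll. Strong convergence rates and temporal regularity for Cox–Ingersoll–Ross processes and Bessel processes with accessible boundaries. arXiv preprint, 2014.
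16. J. Lehec. The Langevin Monte Carlo algorithm in the non-smooth log-concave case. *Ann. Appl. Probab.* 33, 2023.
17. D. Lépingle. Boundary behavior of a constrained Brownian motion between reflecting-repellent walls. *Probab. Math. Statist.* 30, 2010.
18. Yu. Nesterov. *Introductory Lectures on Convex Optimization.* Kluwer, 2004.
19. Yu. Nesterov, A. Nemirovskii. *Interior-Point Polynomial Algorithms in Convex Programming.* SIAM, 1994.
20. A. Neuenkirch, L. Szpruch. First order strong approximations of scalar SDEs defined in a domain. *Numer. Math.* 128, 2014.
21. H.-L. Ngo, D. Taguchi. Semi-implicit Euler–Maruyama approximation for noncolliding particle systems. *Ann. Appl. Probab.* 30, 2020.
22. H.-L. Ngo, D. Taguchi. Numerical schemes for radial Dunkl processes. arXiv preprint, 2024.
23. R. Pettersson. Approximations for stochastic differential equations with reflecting convex boundaries. *Stochastic Process. Appl.* 59, 1995.
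24. L. Słomiński. Euler's approximations of solutions of SDEs with reflecting boundary. *Stochastic Process. Appl.* 94, 2001.
25. H. Tanaka. Stochastic differential equations with reflecting boundary condition in convex regions. *Hiroshima Math. J.* 9, 1979.

## A Technical proofs

In both proofs $\psi(x)=\sqrt{1+|x-x_0|^2}$. This function is convex, with $|\nabla\psi|\le1$ and $\|\nabla^2\psi\|\le1$.

### A.1 Proof of Lemma 1

Proposition 1(1) gives $-\langle\nabla\psi(X_t),dA_t\rangle\le\beta\vartheta\,dt$ and $\psi(p(z))\le\psi(z)+\beta\vartheta h$. Moreover $|b|\le C\psi$. By Itô's formula and Taylor's formula,

$$
d\psi(X_t)\le C\psi(X_t)\,dt+\langle\nabla\psi(X_t),dW_t\rangle,
$$

$$
\psi(Y_{k+1})\le(1+Ch)\psi(Y_k)+\langle\nabla\psi(Y_k),\xi_k\rangle+\tfrac12|\xi_k|^2 .
$$

Gronwall's inequality bounds each supremum by $C\big(1+\sup|M|+\sum_k|\xi_k|^2\big)$, where $M$ is a stochastic integral with quadratic variation at most $T$. The exponential martingale inequality and the chi-square tail bound give the result. ∎

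### A.2 Proof of Lemma 3

We use coupling by change of measure, as in [4]. We may assume $\phi\le1$. Let $\pi=\mathbf 1_Ke^{-2\beta f-2\psi}dx$. By Proposition 1(3), $e^{-2\beta f}$ grows at most polynomially. Hence $\pi$ is finite, and it is invariant for (1) with drift $-\nabla\psi$.

By Lemma 1 and the Markov property, it suffices to estimate $\mathbb E_x\phi(X_\eta)$ for $x\in K\cap B(0,R)$. Let

$$
B=B\big(x+\sqrt\eta\,(\hat x-x),\ r_0\sqrt\eta/2\big).
$$

On $B$ we have $\rho\ge r_0\sqrt\eta/2$. Items 3 and 4 of Proposition 1, with base point $x_0$, give

$$
\pi(B)\ge e^{-CL},\qquad\int\phi\,d\pi\le e^{CL}r^{2\beta}\int\phi . \tag{11}
$$

For $x'\in B$, let $X'$ solve (1) from $x'$ with drift $-\nabla\psi$. On $[0,\eta)$, let $\tilde X$ solve (1) from $x$ with the same noise and with drift

$$
-\nabla\psi(\tilde X_s)+u_s,\qquad u_s=-\frac{\tilde X_s-X'_s}{\eta-s}.
$$

This drift is Lipschitz on compact subintervals of $[0,\eta)$. The monotonicity of $\nabla f$, $\nabla\psi$ and the normal cone gives

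$$
|\tilde X_s-X'_s|\le|x-x'|\,(\eta-s)/\eta .
$$

Thus $\tilde X_{\eta-}=X'_\eta$ and $|u_s|\le C/\sqrt\eta$. Since $|b|\le CL$ and $\eta\le L^{-6}$, it follows that

$$
\int_0^\eta\big|u_s-\nabla\psi(\tilde X_s)-b(\tilde X_s)\big|^2ds\le C .
$$

By Girsanov's theorem, $\tilde X$ has the law of the original diffusion under a measure whose density has bounded moments of every fixed order. Hölder's inequality gives, for $q>1$,

$$
\big(\mathbb E_x\phi(X_\eta)\big)^q\le C_q\,\mathbb E_{x'}\phi(X'_\eta).
$$

We integrate over $x'\in B$ with respect to $\pi$. Invariance and (11) yield

$$
\mathbb E_x\phi(X_\eta)\le C_qe^{CL}\Big(r^{2\beta}\int\phi\Big)^{1/q}.
$$

Finally, $a^{1/q}\le h^{-2(1-1/q)}(a+h^2)$ for all $a\ge0$. Taking $q$ close to one proves the lemma. ∎
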